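# A boundedly generated, uniformly simple lattice in a product of trees, and the positive theory of finitely presented simple groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a group acting freely and cocompactly on a product of two regular trees that is both uniformly simple and a product of finitely many cyclic subgroups. The construction is explicit, and the proof of simplicity uses no normal subgroup theorem. All words have uniformly bounded width in this group, so its positive theory is non-trivial. In the opposite direction, we show that the Bestvina–Fujiwara condition forces trivial positive theory. This applies to finitely presented simple Kac–Moody groups.

## 1. Introduction

A first-order sentence is *positive* if it contains no negation. A group has *trivial positive theory* if every positive sentence true in it is true in all groups. Non-abelian free groups have this property [Me]. Casals-Ruiz, Garreta, Kazachkov and de la Nuez González [CGKN] constructed finitely generated simple groups with trivial positive theory, and asked:

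1. Is there a finitely presented simple group with trivial positive theory?
2. Do the simple Kac–Moody groups studied by Caprace and Fujiwara have trivial positive theory?
3. Do Burger–Mozes groups, the simple cocompact lattices in products of two trees, have trivial positive theory?

Our main theorem concerns the third question. A group $G$ is *boundedly generated* if $G=\langle g_1\rangle\cdots\langle g_k\rangle$ for some $g_1,\dots,g_k$. It is *uniformly simple* if there is $N$ such that, for every $g\ne1$, every element of $G$ is a product of at most $N$ conjugates of $g^{\pm1}$.

**Theorem A.** *For all even $m\ge 948$ and $n\ge 442$ there is a group $G$, acting freely and cocompactly on the product of the regular trees of degrees $m$ and $n$, that is boundedly generated and uniformly simple. It is torsion-free and finitely presented, and it is an amalgam of two finitely generated free groups over a subgroup of finite index.*

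Since $G$ contains a non-abelian free group, every word $w\neq1$ has a non-trivial value in $G$. So every element of $G$ is a product of at most $N$ values of $w^{\pm1}$, with $N$ independent of $w$. In particular, $G$ satisfies the non-trivial positive sentence "every element is a product of $N$ commutators".

Thus Question 3 has a negative answer for this class of lattices. We do not decide it for the particular examples in [BM], although each of them embeds in a group as in Theorem A (see the end of Section 6).

For the first two questions, let $G$ act by isometries on a space with base point $o$, and let $a,b\in G$ have undistorted orbits. Following [BF1, BF2], call them *independent* if $(m,n)\mapsto d(a^mo,b^no)$ is proper. Write $a\sim b$ if there is $C$ such that, for arbitrarily large $n$, there are $g\in G$ and $n'\geq0$ with
$$d(o,go)\le C,\qquad d(a^no,gb^{n'}o)\le C .$$

**Theorem B.** *Suppose that $G$ contains independent elements $a\not\sim b$ that are either loxodromic for an action on a geodesic hyperbolic space, or contracting for an action on a complete CAT(0) space. Then $G$ has trivial positive theory.*

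No properness of the action or of the space is assumed.

**Corollary C.** *A split Kac–Moody group over a field whose Weyl group is irreducible, non-spherical and non-affine has trivial positive theory, and so does its quotient by the centre. In particular, Questions 1 and 2 have positive answers.*

### Previous results and what is new

**Bounded generation.** The classical examples are isotropic arithmetic groups such as $\mathrm{SL}_3(\mathbb Z)$ [CK]. Corvaja, Rapinchuk, Ren and Zannier [CRRZ] proved that a boundedly generated linear group in characteristic zero consisting of semisimple elements is virtually abelian. In positive characteristic every boundedly generated linear group is virtually abelian [ALP]. These results exclude cocompact arithmetic lattices. Muranov [Mu] constructed an infinite boundedly generated simple group by means of an infinite presentation.

**Uniform simplicity.** The known infinite finitely presented uniformly simple groups come from dynamical constructions, such as relatives of Thompson's groups; see [HL]. Avni and Meiri [AM] proved that conjugacy classes have finite width in certain cocompact arithmetic lattices, which are residually finite. Burger–Mozes groups have no unbounded quasimorphisms [BMo], but that property does not bound commutator width (see [CFH]).

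To our knowledge, Theorem A gives the first example of each of the following:

- an infinite finitely presented simple group that is boundedly generated;
- a boundedly generated CAT(0) group that is not virtually abelian;
- an infinite uniformly simple group with a finite classifying space.

The method is also new. Earlier proofs of simplicity for lattices, such as [BM, CR, Ra, LW], rely on normal subgroup theorems modelled on that of Margulis. Ours is combinatorial.

**Positive theory.** Triviality was known for many groups acting on trees [CGN] and for acylindrically hyperbolic groups [AF], which are never simple. The simple examples in [CGKN] and [CFH] are not finitely presented. Theorem B gives the extension to hyperbolic spaces asked for in [CGN, §9.1].

Sections 2–6 prove Theorem A. Sections 7–8 are independent of them and prove Theorem B and Corollary C. We write $[g,h]=ghg^{-1}h^{-1}$.

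## 2. Tables

An *alphabet* is a finite set $A$ with a fixed-point-free involution $a\mapsto a^{-1}$. We write $F(A)$ for the corresponding free group and $T_A$ for its Cayley tree, of degree $|A|$.

Let $A$ and $B$ be disjoint alphabets, called *horizontal* and *vertical*. A *table* on $(A,B)$ is a set $R$ of words of length four, with letters alternately in $A$ and $B$, such that:

- $R$ is closed under cyclic permutation and inversion, and contains no word $abab$;
- each word $ab$ or $ba$, with $a\in A$ and $b\in B$, begins exactly one element of $R$.

The definition is symmetric in $A$ and $B$. Put $\Gamma(A,B)=(F(A)*F(B))/\langle\!\langle R\rangle\!\rangle$. This is the fundamental group of a one-vertex square complex whose link is complete bipartite. The following facts are standard [BM, Wi].

**(T1)** $\Gamma(A,B)$ is torsion-free and acts freely on $T_A\times T_B$, transitively on vertices. The groups $F(A)$ and $F(B)$ embed as the stabilisers of the base vertices of $T_B$ and $T_A$, respectively. Every element is uniquely $uv$ with $u\in F(A)$ and $v\in F(B)$.

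**(T2)** The action of $v\in F(B)$ on $T_A$ sends a reduced word $u$ to the reduced word $u'$ defined by $vu=u'v'$ with $v'\in F(B)$. It preserves lengths and the prefix relation. One computes it by pushing the letters of $v$ through $u$, using the relations $ba=a'b'$.

In a relation $ba=a'b'$, the pair $(a,b')$ determines $b$. Hence:

**(T3)** For a fixed horizontal word $u$, the *exit map* $b\mapsto b'$ defined by $bu=u'b'$ is a permutation of $B$.

We say that $B$ is *level-transitive on $A$* if $F(B)$ is transitive on the reduced $A$-words of each length. We use the same term with the roles exchanged. A pair of subalphabets $(A',B')$ is a *subtable* if the relators that use only their letters form a table on $(A',B')$. Then $\Gamma(A',B')\le\Gamma(A,B)$ by (T1).

### Three constructions

**Twists.** Let $\pi$ be a permutation of $A$ commuting with inversion. The relations $bab^{-1}=\pi(a)$ define a table on $(A,\{b\}^\pm)$, where $S^\pm$ denotes $S\cup S^{-1}$. We say that $b$ *twists by $\pi$*. We call $\pi$ *cyclic* on a subalphabet if that subalphabet is a single orbit. Such permutations exist: take $x_1\mapsto\dots\mapsto x_q\mapsto x_1^{-1}\mapsto\dots\mapsto x_q^{-1}\mapsto x_1$.

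**Passive coordinates.** Let $P$ be a finite set with an involution, possibly with fixed points. A table on $(A,B)$ gives a table on $(A\times P,B)$, with relations $b(a,p)=(a',p)b'$ whenever $ba=a'b'$. Sets of integers carry the trivial involution.

**Patching.** Suppose that tables are given on pairs of subalphabets $(A_i,B_i)$ and that the sets $A_i\times B_i$ are pairwise disjoint. Adding $ab=ba$ for all remaining pairs gives a table on $(A,B)$.

Patching and product alphabets already appear in [BM].

### An arithmetic odometer

For a prime $p\equiv1\pmod 4$, let $Q_p$ be the set of the $p+1$ integer quaternions of norm $p$ with odd positive real part. Conjugation makes it an alphabet.

We use the following classical fact [Mo, BM]. For distinct such primes $p,l$, the quaternion identities $ba=\pm a'b'$ define a table on $(Q_p,Q_l)$. Its group is the group generated by $Q_p\cup Q_l$ modulo rational scalars. The tree $T_{Q_p}$ is the Bruhat–Tits tree of $\mathrm{PGL}_2(\mathbb Q_p)$, based at the lattice $\mathbb Z_p^2$, and the action comes from an isomorphism $\mathbb H(\mathbb Z_p)\cong M_2(\mathbb Z_p)$.

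Let $z=1+2i+2j+2k\in Q_{13}$.

**Lemma 2.1.** *For $p\in\{5,17\}$ there is $r\geq1$ such that any two reduced $Q_p$-words of the same length $n\ge r$ with the same first $r$ letters lie in one $\langle z\rangle$-orbit. For $p=5$, the group $\langle z\rangle$ is transitive on the reduced words of each length.*

*Proof.* Write $z=1+2\omega$, so $\omega^2=-3$. Since $-3$ is not a square modulo $p$, the ring $\mathcal O=\mathbb Z_p[\omega]$ is the ring of integers of the unramified quadratic extension of $\mathbb Q_p$. Thus $\mathbb Z_p^2$ is a free $\mathcal O$-module of rank one. The sphere of radius $n$ in the tree is therefore
$$\mathbb P^1(\mathbb Z/p^n)=U_n:=(\mathcal O/p^n)^\times/(\mathbb Z/p^n)^\times ,$$
a group of order $(p+1)p^{n-1}$. The element $z$ acts by multiplication, and taking prefixes corresponds to reduction.

Write $z^{p+1}=a+b\omega$ with $a,b\in\mathbb Z$. Then $p\mid b$ and $p\nmid a$. Also $b\ne0$, since $z$ has infinite order modulo scalars. Let $p^r$ exactly divide $b$. By the binomial theorem, $z^{p+1}$ has order $p^{n-r}$ in $U_n$. So it generates the kernel of $U_n\to U_r$, which proves the first claim.

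For $p=5$ we have $z^2=-11+4\omega$, $z^3=-35-18\omega$ and $z^6=253+1260\omega$. Hence $r=1$ and $z$ generates $U_1$. ∎

Put $E=Q_5=\{e_0,e_1,e_2\}^\pm$ and $D=Q_{13}$. We call the table on $(E,D)$ the *engine*. By Lemma 2.1, $D$ is level-transitive on $E$.

**Lemma 2.2.** *Suppose that a table on $(A,B)$ contains the engine as a subtable. Suppose also that every $x\in A\setminus E$ is conjugated into $E$ by an element of $F(B)$ commuting with $e_0$. Then $B$ is level-transitive on $A$.*

*Proof.* Consider a reduced word beginning with $e_0^kx$, where $k\geq 0$. By hypothesis we can move it to a reduced word beginning with $e_0^kx'$, where $x'\in E$. The engine moves this to a word beginning with $e_0^{k+1}$. By induction every reduced word can be moved to a power of $e_0$. ∎

## 3. The lattice

Fix any table $(A_*,B_*)$; empty alphabets are allowed. Let $D'$ and $Z$ be two further copies of $Q_{13}$, and let $E'=\{f_0,f_1,f_2\}^\pm$ be a copy of $E$. Put $E_j=E\times\{j\}$ and $\widehat E=E_0\sqcup E_1$. The two letters
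$$o_0=(e_0,0),\qquad o_1=(e_1,1)$$
are called *blanks*.

The horizontal alphabet is $A=A_0\sqcup A_1$, where
$$
\begin{aligned}
A_0&=E_0\sqcup D'\sqcup\{h_0,h_1\}^\pm, \qquad X=A_0\sqcup E_1,\\
A_1&=E_1\sqcup (X\times X)\sqcup Z\sqcup\{c,h\}^\pm\sqcup A_* .
\end{aligned}
$$
Thus $|A_0|=24$, $|X|=30$ and $|A|=948+|A_*|$. Take a symbol $*$ with $*^{-1}=*$, identify $x\in X$ with $(x,*)$, and put
$$\widehat X=X\times(X\sqcup\{*\})\subset A .$$

Let $I=\{1,\dots,23\}$, and let $S_k=\{s_k\}^\pm\times I$ for $k=0,1$. The vertical alphabet is $B=B_0\sqcup B_1$, where
$$
\begin{aligned}
B_0&=(D\times I)\sqcup S_0\sqcup S_1\sqcup E'\sqcup B_*,\\
B_1&=Y\sqcup\{\sigma,\tau\}^\pm,\qquad Y=D\sqcup\{s,t\}^\pm .
\end{aligned}
$$
Thus $|Y|=18$, $|B_0|=420+|B_*|$ and $|B|=442+|B_*|$. The size of $I$ is chosen so that
$$|I|=23>22=|B_1|. \tag{3.1}$$

First define a table on $(X,Y)$ by patching two pieces: the engine on $(E_0,D)$, and a twist by $s$ that fixes $o_0$ and is cyclic on $X\setminus\{o_0\}^\pm$.

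Now define the table on $(A,B)$ by patching the following blocks, where $k=0,1$.

| Block | Horizontal | Vertical | Relations |
|---|---|---|---|
| 1 | $\widehat E$ | $D\times I$ | The engine, with passive coordinates $\{0,1\}$ and $I$. |
| 2 | $D'$ | $E'$ | The engine, with the roles exchanged. |
| $3_k$ | $A\setminus\{h_k\}^\pm$ | $S_k$ | Each $(s_k,i)$ twists by the permutation $\pi_k$ below. |
| $4_k$ | $\{h_k\}^\pm$ | $B_0\setminus S_{1-k}$ | $h_k$ twists, fixing $f_0^{\pm1}$ and cyclically on the other letters. |
| 5 | $\{h\}^\pm$ | $B_1\cup\{f_1\}^\pm$ | $h$ twists cyclically. |
| 6 | $\widehat X$ | $Y$ | The table on $(X,Y)$, with passive coordinate $X\sqcup\{*\}$. |
| 7 | $\widehat X$ | $\{\sigma,\tau\}^\pm$ | $\sigma$ twists by $(x,*)\leftrightarrow(x,x)$, and $\tau$ by $(x,y)\leftrightarrow(y,x)$, for $x,y\in X$. Other letters are fixed. |
| 8 | $Z$ | $Y$ | The table on $(Q_{13},Q_{17})$, for any identification $Y\cong Q_{17}$ of alphabets. |
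| 9 | $A_*$ | $B_*$ | The given table. |

The permutation $\pi_k$ fixes the blanks and their inverses. It is cyclic on $A_0\setminus\{o_0,h_k\}^\pm$ and cyclic on $A_1\setminus\{o_1\}^\pm$.

We check that the blocks are disjoint. The vertical sides of blocks $1,2,3_0,3_1,9$ are disjoint subsets of $B_0$. Blocks 6, 7 and 8 are mutually disjoint and have vertical sides in $B_1$. Apart from block $4_k$, the letter $h_k$ occurs only in blocks $3_{1-k}$, 6 and 7, whose vertical sides miss $B_0\setminus S_{1-k}$. Apart from block 5, the letter $h$ occurs only in blocks $3_0$ and $3_1$, whose vertical sides miss that of block 5.

Let $\Gamma=\Gamma(A,B)$. Let $G$ be the kernel of the homomorphism $\Gamma\to(\mathbb Z/2)^2$ that counts horizontal and vertical letters modulo 2.

**Lemma 3.1.**

(a) *$(X,Y)$ is a subtable, and $Y$ is level-transitive on $X$.*

(b) *$(A_0,B_0)$ is a subtable, and $A_0$ is level-transitive on $B_0$.*

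(c) *$A$ is level-transitive on $B$.*

(d) *The letter $c$ commutes with $B\setminus(S_0\cup S_1)$, the letter $\sigma$ commutes with $Z$, and $E'$ commutes with $\widehat E$.*

(e) *Every letter of $A_1\setminus\{o_1\}^\pm$ is conjugate to $c$ under $F(B)$. Every letter of $B_1\cup\{f_1\}^\pm$ is conjugate to $t$.*

*Proof.* (a) This follows from block 6 and Lemma 2.2, using powers of $s$.

(b) Only blocks 1–4 meet $A_0\times B_0$. Each preserves $A_0$ and $B_0$, so $(A_0,B_0)$ is a subtable. Every letter of $B_0\setminus E'$ is conjugated to $f_1$ by a power of $h_0$ or of $h_1$, and both commute with $f_0$. Apply Lemma 2.2 to block 2.

(c) Argue as in (b), using powers of $h$ for the letters of $B_1$. The letter $h$ commutes with $f_0$.

(d) These pairs lie in no block.

(e) Use blocks $3_0$ and 5. ∎

## 4. Compressing horizontal words

The next lemma drives both halves of Theorem A. It rewrites an arbitrary horizontal word in a small alphabet, while keeping the vertical words on *both* sides inside $F(B_0)$.

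**Lemma 4.1.** *Every reduced word $w\in F(A)$ lies in $F(B_0)\,p\,F(B_0)$ for some reduced word $p\in F(\widehat E)$ of the same length.*

*Proof.* Let $\mu\in D\cup\{s_0,s_1\}$. By (T3), the 23 letters $(\mu,i)$ have distinct exits when pushed through $w$. By (3.1), at least one exit lies in $B_0$. So for some $i$,
$$(\mu,i)\,w=w'b'\qquad\text{with } b'\in B_0 .$$
Call the replacement of $w$ by $w'$ a *$\mu$-move*. A $\mu$-move is always available. It preserves reducedness, length and the double coset $F(B_0)wF(B_0)$.

The index $i$ depends on the whole word, but the following effects do not depend on $i$.

- If $\mu\in D$, the move acts on any prefix over $\widehat E$ by applying $\mu$ to its first coordinates. The second coordinates are unchanged.
- If $\mu=s_k$, the move applies $\pi_k$ to each letter of any prefix that avoids $h_k^{\pm1}$.

Call a word over $\widehat E$ *good* if its first coordinates form a reduced $E$-word. Suppose that $w$ has a good proper prefix, possibly empty. We show that moves produce a longer good prefix; the lemma then follows by induction.

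The engine is level-transitive. So $D$-moves turn the good prefix into the word $p$ in $o_0,o_1$ that has the same second coordinates. Let $x$ be the letter that now follows $p$.

If $x\in\{o_0,o_1\}^\pm$, then $px$ is a reduced word in the blanks and their inverses. It is good, because the first coordinate is injective on these four letters.

Otherwise choose $k$ with $x\ne h_k^{\pm1}$. The $\pi_k$-orbit of $x$ contains $(e_2,j)$ for some $j$, and $\pi_k$ fixes the letters of $p$. Repeated $s_k$-moves therefore produce the good prefix $p\,(e_2,j)$. ∎

## 5. Bounded generation

Call a subset of $\Gamma$ *small* if it lies in a finite product whose factors are finite sets, $\langle c\rangle$ or $\langle t\rangle$. Finite unions, finite products and conjugates of small sets are small. By Lemma 3.1(e), $\langle x\rangle$ is small for each letter $x$ listed there.

**Proposition 5.1.** *$\Gamma$ is small.*

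*Proof.* **Step 1: the set $C=\{v\sigma^{\pm1}v^{-1}: v\in F(Y)\}$ is small.**

Apply Lemma 2.1 to block 8, regarding $z$ as a letter of $Z$. Let $v\in F(Y)$ be reduced of length $n\ge r$. Let $v_0$ be its prefix of length $r$, and let $y$ be the last letter of $v_0$. There are $N\in\mathbb Z$ and $\zeta\in F(Z)$ with
$$z^Nv_0y^{n-r}=v\zeta .$$
Since $\zeta$ commutes with $\sigma$,
$$v\sigma^{\pm1}v^{-1}=z^Nv_0\,y^{n-r}\sigma^{\pm1}y^{r-n}\,v_0^{-1}z^{-N}.$$
There are finitely many choices of $v_0$ and finitely many words of length less than $r$. The groups $\langle z\rangle$ and $\langle y\rangle$ are small. Hence $C$ is small.

**Step 2: $F(X)$ is small.**

For words $u=x_1\cdots x_n$ and $u'=x'_1\cdots x'_n$ over $X$, put
$$(u|u')=(x_1,x_1')\cdots(x_n,x'_n).$$
Suppose that $u$ and $u'$ are reduced. By Lemma 3.1(a) there are $v,v'\in F(Y)$ with $vu=u'v'$. The second coordinate in block 6 is passive, so the same $v,v'$ satisfy $v(u|u)=(u'|u)v'$. Block 7 gives $(u|u)=\sigma u\sigma^{-1}$. Therefore
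$$(u'|u)=v\sigma u\sigma^{-1}v'^{-1}=(v\sigma v^{-1})\,u'\,(v'\sigma^{-1}v'^{-1})\in Cu'C .$$
By symmetry $(u|u')\in CuC$. Since $(u|u')=\tau(u'|u)\tau^{-1}$ and $C=C^{-1}$, we obtain
$$u\in C\tau C\,u'\,C\tau^{-1}C .$$
Take $u'=a^n$ with $a=(e_2,1)$. As $\langle a\rangle$ is small, so is $F(X)$.

**Step 3.** Recall that $A_0$ and $\widehat E$ lie in $X$. Lemmas 3.1(b), 4.1 and 3.1(c) give, in turn,
$$
\begin{aligned}
F(B_0)&\subset F(A_0)\,\langle f_1\rangle\, F(A_0),\\
F(A)&\subset F(B_0)\,F(\widehat E)\,F(B_0),\\
F(B)&\subset F(A)\,\langle f_1\rangle\, F(A).
\end{aligned}
$$
So these three groups are small, and so is $\Gamma=F(A)F(B)$. ∎

**Corollary 5.2.** *$G$ is boundedly generated. Moreover, there are a finite set $\Omega\subset G$ and an integer $N_0$ such that every element of $G$ is a product of at most $N_0$ $\Gamma$-conjugates of elements of $\Omega$.*

*Proof.* Write $\langle c\rangle=\langle c^2\rangle\{1,c\}$, do the same for $t$, and move all finite factors to the right. By Proposition 5.1, $\Gamma$ is then a finite union of sets
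$$\langle g_1\rangle\cdots\langle g_k\rangle\gamma ,$$
where each $g_i$ is conjugate to $c^2$ or $t^2$. The group $G$ is the union of those sets for which $\gamma\in G$. Hence it is a finite product of cyclic subgroups.

By Lemma 3.1(e), some $\gamma_0\in\Gamma$ conjugates $c$ to $c^{-1}$. The abelian group $\langle c,t\rangle$ maps onto $\Gamma/G$, so we may take $\gamma_0\in G$. Then
$$c^{2m}=(c^m\gamma_0c^{-m})\,\gamma_0^{-1}$$
is a product of two conjugates of $\gamma_0^{\pm1}$. The same argument applies to $t$. The second claim follows. ∎

## 6. Uniform simplicity

Until the end of Lemma 6.3, conjugates are taken in $\Gamma$.

**Lemma 6.1.** *Let $(A',B')$ be $(A,B)$ or $(A_0,B_0)$, and let $1\ne g\in\Gamma(A',B')$. There is $u\in F(A')$ of even length with $1\ne[g,u]\in F(A')$.*

*Proof.* We first show that the kernel $K$ of the action of $\Gamma(A',B')$ on $T_{A'}$ is trivial. It is a normal subgroup contained in $F(B')$. For $v\in K$ and $u\in F(A')$ we have $uv=(uvu^{-1})u$, so $K$ is invariant under the action of $F(A')$ on vertical words.

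If $K\ne1$, then by Lemma 3.1 it contains all reduced $B'$-words of some positive length. Comparing words that differ only in their last letter shows that $K$ contains every $b^{-1}b'$. In particular it contains $(s_0,1)^2$. This is impossible, since $\pi_0$ has an orbit of length 20 in $A_0$.

The tree $T_{B'}$ is locally finite, so
$$U=\{u\in F(A'):\ |u|\text{ is even and } gug^{-1}\in F(A')\}$$
has finite index in $F(A')$. The attracting ends of its non-trivial elements are dense in $\partial T_{A'}$. If $g$ centralised $U$, it would fix all these ends and so act trivially on $T_{A'}$. Hence some $u\in U$ does not commute with $g$. ∎

Put $\Sigma=\{[c,xy]:x,y\in X\}$.

**Proposition 6.2.** *For every $1\ne g\in\Gamma$, each element of $\Sigma$ is a product of at most 32 conjugates of $g^{\pm1}$.*

*Proof.* We first find $1\neq w\in F(X)$ that is a product of at most 8 conjugates of $g^{\pm1}$.

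By Lemma 6.1, some non-trivial element of $F(A)$ is a product of two such conjugates. By Lemma 4.1 it is conjugate to $pv$, with $1\ne p\in F(\widehat E)$ and $v\in F(B_0)$. If $v=1$, take $w=p$.

If $v\neq1$, then some $f\in\{f_0,f_1\}$ does not commute with $v$. Since $f$ commutes with $p$,
$$[f,pv]=p\,[f,v]\,p^{-1}.$$
So $1\ne[f,v]\in F(B_0)$ is a product of four conjugates of $g^{\pm1}$. Lemma 6.1 for $(A_0,B_0)$ now gives the required $w\in F(A_0)\subset F(X)$.

Let $u$ be any reduced $X$-word of the same length as $w$. By Lemma 3.1(a),
$$u=(v_1wv_1^{-1})\,v_2\qquad\text{for some }v_1,v_2\in F(Y).$$
The letter $c$ commutes with $F(Y)$. So $[c,u]=[c,v_1wv_1^{-1}]$ is a product of at most 16 conjugates of $g^{\pm1}$.

Finally, each $xy$ equals $u^{-1}u'$ for two such words $u,u'$: take words with a common prefix and last letters $x^{-1}$ and $y$. The commutator $[c,u^{-1}u']$ is a product of conjugates of $[c,u]^{-1}$ and $[c,u']$. ∎

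**Lemma 6.3.** *The normal closure of $\Sigma$ in $\Gamma$ is $G$.*

*Proof.* Clearly $\Sigma\subset G$. It suffices to show that $\bar\Gamma=\Gamma/\langle\!\langle\Sigma\rangle\!\rangle$ has order at most 4. We compute in $\bar\Gamma$.

There $c$ commutes with $h_k^2$ and with $B\setminus(S_0\cup S_1)$. The long cycle of block $4_k$ has length at least 372 and avoids $S_{1-k}$. It splits into two orbits of $h_k^2$, each of size at least $186>46=|S_k|$. So every letter of $S_k$ is conjugate under $\langle h_k^2\rangle$ to a letter outside $S_0\cup S_1$. Hence $c$ commutes with all of $B$.

By Lemma 3.1(e), all letters of $A_1\setminus\{o_1\}^\pm$ now equal $c$. Conjugation by $\sigma$ carries $X$ into $X\times X$, so all letters of $X$ equal $c$ too. Thus every horizontal letter equals $c$, which is central and satisfies $c^2=1$.

Each relation $ab=b'a'$ now gives $b=b'$. By Lemma 3.1(c), all vertical letters equal a single element $b$, and $b^2=1$. Hence $|\bar\Gamma|\le4$. ∎

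**Proof of Theorem A.** By Lemma 6.3, each element of the finite set $\Omega$ is a product of conjugates of elements of $\Sigma^{\pm}$. Combining Corollary 5.2 with Proposition 6.2 gives an integer $N_1$ with the following property:

$(\ast)$ *for every $1\ne w\in\Gamma$, every element of $G$ is a product of at most $N_1$ $\Gamma$-conjugates of $w^{\pm1}$.*

We must replace $\Gamma$-conjugates by $G$-conjugates. Let $1\ne g\in G$. Let $\gamma_1,\dots,\gamma_4$ represent $\Gamma/G$, and put $g_i=\gamma_ig\gamma_i^{-1}$. Lemma 6.1 gives a non-trivial $w_i\in F(A)\cap G$ that is a product of two $G$-conjugates of $g_i^{\pm1}$.

In the non-abelian free group $F(A)\cap G$, any two non-trivial elements have non-commuting conjugates. Form a non-trivial commutator of conjugates of $w_1,w_2$, another from $w_3,w_4$, and then a non-trivial commutator $w$ of conjugates of these two. For *each* $i$, the element $w$ is a product of eight $G$-conjugates of $g_i^{\pm1}$.

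Given $\gamma\in\Gamma$, choose $i$ with $\gamma\gamma_i\in G$. This shows that $\gamma w\gamma^{-1}$ is a product of eight $G$-conjugates of $g^{\pm1}$. By $(\ast)$, $G$ is uniformly simple with $N=8N_1$.

Bounded generation is Corollary 5.2. By (T1), $G$ is torsion-free and acts freely and cocompactly on $T_A\times T_B$, so it is finitely presented. Taking a commuting table for $(A_*,B_*)$ realises all the stated degrees.

Finally, $G$ acts on $T_B$ without inversion and with two orbits of vertices. It has no quotient $\mathbb Z$, so the quotient graph is a single edge. The vertex groups are isomorphic to $F(A)\cap G$, and the edge group has index $|B|$ in each. ∎

Since $(A_*,B_*)$ is a subtable, every infinite simple subgroup of $\Gamma(A_*,B_*)$ lies in $G$. The simple groups of [BM] are subgroups of groups defined by tables, so each embeds in such a $G$.

## 7. Trivial positive theory: hyperbolic spaces

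Let $G$ act on a geodesic hyperbolic space as in Theorem B. Write $F_k=F(x_1,\dots,x_k)$.

**Proposition 7.1.** *For all $k,T\ge1$ there are $g_1,\dots,g_k\in G$ with the following property. Given any $T$ pairs $(a,b)\in G^2$, there is a map $\varphi:G\to F_k$ such that*

- *$\varphi(g_i)=x_i$ for all $i$;*
- *$\varphi(g^{-1})=\varphi(g)^{-1}$ for all $g$;*
- *$\varphi(ab)=\varphi(a)\varphi(b)$ for each given pair.*

**Proof of Theorem B for hyperbolic spaces.** By [CGN, Theorem F], a group with non-trivial positive theory satisfies a non-trivial positive $\forall\exists$-sentence. So suppose that $G$ satisfies
$$\forall x_1\dots x_k\ \exists \bar y\ \bigvee_l \Theta_l(\bar x,\bar y)=1,$$
where each $\Theta_l$ is a finite system of words. Let $T$ bound the total length of each system, and take $\bar g$ from Proposition 7.1. Choose $l$ and $\bar h$ with $\Theta_l(\bar g,\bar h)=1$.

Apply the proposition to the pairs formed by the value of a prefix of a word of $\Theta_l$ and the value of the next letter. Note that $\varphi(1)=\varphi(1)^{-1}$, so $\varphi(1)=1$. We obtain $\Theta_l(\bar x,\varphi(\bar h))=1$ in $F_k$. Thus the sentence holds in every group. ∎

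The map $\varphi$ will read markers along geodesics, as in Merzlyakov's argument [Me]. Whether a geodesic contains a marker is only coarsely defined. We resolve this by choosing a generic threshold, an idea related to the canonical representatives of Rips and Sela [RS].

**Proof of Proposition 7.1.** By [BF1, Proposition 2], $G$ contains infinitely many loxodromic elements which, together with their inverses, are pairwise inequivalent. Put $M=60T$. Choose $2kM$ of them and name them $\alpha_{ij},\beta_{ij}$, for $1\le i\le k$ and $1\le j\le M$. Let $\Phi$ consist of these elements and their inverses.

Below, $L$ is a sufficiently large number. Implied constants depend only on the space, $o$ and $\Phi$, and never on $L$. We write $(p|q)_u$ for the Gromov product.

**Colours.** An oriented geodesic segment has *colour* $f\in\Phi$ if its endpoints are $O(1)$-close to $go$ and $gf^mo$, in that order, for some $g\in G$ and $m\ge0$. By the Morse lemma, subsegments inherit colours. This enlarges the tolerance, but we do so only a bounded number of times. Inequivalence gives:
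$$\text{a segment with two different colours has length }O(1). \tag{7.1}$$
Inequivalent elements have distinct attracting points. So $(f^mo\,|\,f'^{m'}o)_o=O(1)$ for distinct $f,f'\in\Phi$ and all $m,m'\ge0$.

**Markers.** Choose $n$ such that $d(o,f^no)\ge10L$ for all $f\in\Phi$. A *marker of index $j$* is a labelled triple $\mathfrak m=(\mathfrak m^-,\mathfrak m^0,\mathfrak m^+)$ of one of two kinds:

- $g(\alpha_{ij}^{-n}o,\ o,\ \beta_{ij}^no)$, with label $x_i$, incoming colour $\alpha_{ij}$ and outgoing colour $\beta_{ij}$;
- the reverse triple, with label $x_i^{-1}$, incoming colour $\beta_{ij}^{-1}$ and outgoing colour $\alpha_{ij}^{-1}$.

The outgoing colour determines the index and the label. We call $\mathfrak m^0$ the *centre*.

A marker is a *candidate* for a pair of points $(p,q)$ if
$$(p|\mathfrak m^-)_{\mathfrak m^0}\ge L/2\qquad\text{and}\qquad (q|\mathfrak m^+)_{\mathfrak m^0}\ge L/2 .$$
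Since $(\mathfrak m^-|\mathfrak m^+)_{\mathfrak m^0}=O(1)$, hyperbolicity then gives $(p|q)_{\mathfrak m^0}=O(1)$. So the centre is $O(1)$-close to a point $\bar{\mathfrak m}\in[p,q]$. The subsegments of $[p,q]$ of length $L/3$ that end and start at $\bar{\mathfrak m}$ have the incoming and the outgoing colour, respectively.

Suppose that two candidates for $(p,q)$ have centres at most $L/4$ apart. Their outgoing segments overlap in length at least $L/12-O(1)$. By (7.1), the two markers have the same index and label. The segment between them has both their outgoing and their incoming colour, so it has length $O(1)$.

The candidates for $(p,q)$ therefore fall into *clusters*. Each cluster has one index and one label, and its centres form a set of diameter $O(1)$. Centres in different clusters are more than $L/4$ apart. We order the clusters by distance from $p$.

**Reading a word.** For a small $\varepsilon>0$ depending only on the hyperbolicity constant, put
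$$\rho_u(p,q)=\inf\sum_l e^{-\varepsilon(p_{l-1}|p_l)_u},$$
where the infimum is over finite chains from $p$ to $q$ with at least one step. This function is $G$-invariant and satisfies the triangle inequality. The usual estimate for visual metrics [Vä, §5] gives
$$\tfrac12e^{-\varepsilon(p|q)_u}\le\rho_u(p,q)\le e^{-\varepsilon(p|q)_u}.$$
Put $\eta=e^{-\varepsilon L}$ and
$$\Delta_{\mathfrak m}(p,q)=\max\{\rho_{\mathfrak m^0}(p,\mathfrak m^-),\ \rho_{\mathfrak m^0}(q,\mathfrak m^+)\}.$$
If $\Delta_{\mathfrak m}(p,q)<2\eta$, then $\mathfrak m$ is a candidate for $(p,q)$.

Fix an index $j$ and a threshold $\theta\in(\eta/2,\eta)$. Let $W(p,q)\in F_k$ be the ordered product of the labels of those clusters of index $j$ that contain a marker with $\Delta_{\mathfrak m}(p,q)<\theta$. Then $W(gp,gq)=W(p,q)$ and $W(q,p)=W(p,q)^{-1}$. Define $\varphi(g)=W(o,go)$. It satisfies $\varphi(g^{-1})=\varphi(g)^{-1}$.

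**The elements $g_i$.** Put
$$g_i=\alpha_{i1}^n\beta_{i1}^n\cdots\alpha_{iM}^n\beta_{iM}^n .$$
Let $y_0=o,\ y_1,\dots,y_{2M}=g_io$ be the images of $o$ under the partial products. The broken geodesic through them has sides of length at least $10L$, and Gromov products $O(1)$ at its corners. So $[o,g_io]$ splits into $2M$ consecutive pieces, with endpoints $O(1)$-close to the $y_l$ and colours $\alpha_{i1},\beta_{i1},\dots,\beta_{iM}$.

The marker $(y_{2j-2},y_{2j-1},y_{2j})$ has label $x_i$ and satisfies $\Delta_{\mathfrak m}(o,g_io)<\eta/2$.

Conversely, take any candidate of index $j$ for $(o,g_io)$. Its outgoing segment overlaps some piece in length at least $L/6$. By (7.1), its outgoing colour and the colour of that piece must both be $\beta_{ij}$. Likewise its incoming segment overlaps the $\alpha_{ij}$-piece in length at least $L/6$. So its centre is within $L/6+O(1)$ of $y_{2j-1}$, and it lies in the same cluster as the marker above.

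Hence $\varphi(g_i)=x_i$ for every choice of $j$ and $\theta$.

**Choosing $j$.** Each given pair $(a,b)$ determines a triangle $(o,ao,abo)$. Let $(p,q,r)$ be one of these triangles, and let $u$ be a point $O(1)$-close to all three sides. Each side has at most 17 clusters with a centre within $2L$ of $u$. Altogether this involves at most $51T<M$ indices. Choose $j$ to be none of them.

**Choosing $\theta$.** Every candidate $\mathfrak m$ of index $j$ for $(p,q)$ now satisfies $d(\mathfrak m^0,u)>2L$. Its centre lies near $[p,u]$ or near $[u,q]$, and we say accordingly that it is on the *$p$-leg* or the *$q$-leg*. On the $p$-leg we have $(q|r)_{\mathfrak m^0}=d(\mathfrak m^0,u)+O(1)$, so
$$|\Delta_{\mathfrak m}(p,q)-\Delta_{\mathfrak m}(p,r)|\le\rho_{\mathfrak m^0}(q,r)=O\big(e^{-\varepsilon d(\mathfrak m^0,u)}\big). \tag{7.2}$$
The right-hand side is $O(\eta^2)$. Thus a marker on the $p$-leg that contributes to $W(p,q)$ or to $W(p,r)$ is a candidate for both pairs.

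Split these common candidates of index $j$ on the $p$-leg into clusters $K$. The distances from $u$ to the clusters exceed $2L$ and differ from each other by at least $L/4-O(1)$. Summing (7.2) gives
$$\sum_K\Big|\inf_{\mathfrak m\in K}\Delta_{\mathfrak m}(p,q)-\inf_{\mathfrak m\in K}\Delta_{\mathfrak m}(p,r)\Big|=O(\eta^2).$$
So, for $\theta$ outside a set of measure $O(\eta^2)$, the $p$-leg contributes the same word $U_p$ to $W(p,q)$ and to $W(p,r)$.

There are $3T$ legs, and $\theta$ ranges over an interval of length $\eta/2$. For $L$ large, independently of the triangles, some $\theta$ works for all legs. Then
$$W(p,q)W(q,r)=U_pU_q^{-1}\,U_qU_r^{-1}=W(p,r)$$
for each triangle. This says that $\varphi(a)\varphi(b)=\varphi(ab)$. ∎

## 8. CAT(0) spaces and Kac–Moody groups

**Proof of Theorem B for CAT(0) spaces.** Let $(\mathcal X,d)$ be the space. We use the curtain model of Petyt, Spriano and Zalloum [PSZ]. This is an $\mathrm{Isom}(\mathcal X)$-invariant metric $\hat d$ on $\mathcal X$ with the following properties:

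- $(\mathcal X,\hat d)$ is equivariantly quasi-isometric to a geodesic hyperbolic space;
- the identity $(\mathcal X,d)\to(\mathcal X,\hat d)$ is coarsely Lipschitz, and sends geodesics to uniform unparametrised quasi-geodesics;
- contracting isometries are loxodromic for $\hat d$.

It suffices to show that $a$ and $b$ remain independent and inequivalent for $\hat d$.

Let $\ell_a,\ell_b$ be their axes, and let $\pi$ be the projection onto $\ell_a$. Since $\ell_a$ is contracting, there is $C$ such that $[p,q]$ passes within $C$ of $\pi p$ and then of $\pi q$, whenever $d(\pi p,\pi q)$ is large enough [BF2, §3].

Let $x\in\ell_a$, and suppose that $\hat d(p,x)$ is bounded. We claim that $d(\pi p,x)$ is bounded. If it is large, then $[p,x]$ passes near $\pi p$. This geodesic has bounded $\hat d$-diameter, so $\hat d(\pi p,x)$ is bounded. As $\ell_a$ is a quasi-geodesic for $\hat d$, the claim follows.

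Consequently, if $p,q$ are $\hat d$-close to distant points $x,y\in\ell_a$, then $[p,q]$ passes $d$-close to $x$ and then to $y$.

Apply this with $p,q\in\ell_b$. If $a$ and $b$ shared an endpoint for $\hat d$, then $\ell_b$ would pass $d$-close to points arbitrarily far along $\ell_a$, contradicting independence. Now apply it with $p,q$ on translates of $\ell_b$. It shows that $a\sim b$ for $\hat d$ implies $a\sim b$ for $d$. So Section 7 applies. ∎

**Proof of Corollary C.** The group acts on the CAT(0) realisation of its positive building, with the centre acting trivially. The action preserves the Weyl distance, and the stabiliser of the standard apartment acts on that apartment as the Weyl group $\mathcal W$.

Caprace and Fujiwara [CF, §§2, 4, 5] show that $\mathcal W$ contains independent rank-one elements $w_1,w_2$ with no conjugate positive powers. They also show that lifts $a,b$ of such elements to the stabiliser of the apartment are contracting on the building. These lifts are independent, because the apartment is isometrically embedded.

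Suppose that $a\sim b$. Replacing a chamber by an adjacent one changes a Weyl distance by at most one generator. So there is a finite set $P\subset \mathcal W$ with $w_1^n\in Pw_2^{n'}P$ for arbitrarily large $n$ and $n'$. Infinitely many of these equations use the same two elements of $P$. Comparing two of them shows that positive powers of $w_1$ and $w_2$ are conjugate, a contradiction. Hence Theorem B applies.

Take the simply connected group over a sufficiently large finite field, with $\mathcal W$ moreover 2-spherical. Its quotient by the centre is infinite, finitely presented and simple [CR]. These are the groups of Question 2, and they answer Question 1. ∎

## References

- [AF] S. André, J. Fruchter, *Formal solutions and the first-order theory of acylindrically hyperbolic groups*, arXiv:2005.00216.
- [ALP] M. Abért, A. Lubotzky, L. Pyber, *Bounded generation and linear groups*, Internat. J. Algebra Comput. 13 (2003).
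- [AM] N. Avni, C. Meiri, *Conjugacy width in uniform higher rank arithmetic groups of orthogonal type*, arXiv:2304.13173.
- [BF1] M. Bestvina, K. Fujiwara, *Bounded cohomology of subgroups of mapping class groups*, Geom. Topol. 6 (2002).
- [BF2] M. Bestvina, K. Fujiwara, *A characterization of higher rank symmetric spaces via bounded cohomology*, Geom. Funct. Anal. 19 (2009).
- [BM] M. Burger, S. Mozes, *Lattices in product of trees*, Publ. Math. IHÉS 92 (2000).
- [BMo] M. Burger, N. Monod, *Bounded cohomology of lattices in higher rank Lie groups*, J. Eur. Math. Soc. 1 (1999).
- [CF] P.-E. Caprace, K. Fujiwara, *Rank-one isometries of buildings and quasi-morphisms of Kac–Moody groups*, Geom. Funct. Anal. 19 (2010).
- [CFH] R. Coulon, F. Fournier-Facio, M.-C. Ho, *First-order theory of torsion-free Tarski monsters*, arXiv:2508.21244.
- [CGKN] M. Casals-Ruiz, A. Garreta, I. Kazachkov, J. de la Nuez González, *Simple groups with infinite verbal width and the same positive theory as free groups*, arXiv:1911.02117.
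- [CGN] M. Casals-Ruiz, A. Garreta, J. de la Nuez González, *On the positive theory of groups acting on trees*, arXiv:1910.09000.
- [CK] D. Carter, G. Keller, *Bounded elementary generation of $\mathrm{SL}_n(\mathcal O)$*, Amer. J. Math. 105 (1983).
- [CR] P.-E. Caprace, B. Rémy, *Simplicity and superrigidity of twin building lattices*, Invent. Math. 176 (2009).
- [CRRZ] P. Corvaja, A. Rapinchuk, J. Ren, U. Zannier, *Non-virtually abelian anisotropic linear groups are not boundedly generated*, Invent. Math. 227 (2022).
- [HL] J. Hyde, Y. Lodha, *On Ulam widths of finitely presented infinite simple groups*, arXiv:2410.07512.
- [LW] J. Lécureux, S. Witzel, *The Normal Subgroup Theorem for lattices on two-dimensional Euclidean buildings*, arXiv:2605.06163.
- [Me] Yu. I. Merzlyakov, *Positive formulae on free groups*, Algebra i Logika 5 (1966).
- [Mo] S. Mozes, *Actions of Cartan subgroups*, Israel J. Math. 90 (1995).
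- [Mu] A. Muranov, *Diagrams with selection and method for constructing boundedly generated and boundedly simple groups*, Comm. Algebra 33 (2005).
- [PSZ] H. Petyt, D. Spriano, A. Zalloum, *Hyperbolic models for CAT(0) spaces*, arXiv:2207.14127.
- [Ra] N. Radu, *New simple lattices in products of trees and their projections*, arXiv:1712.01091.
- [RS] E. Rips, Z. Sela, *Canonical representatives and equations in hyperbolic groups*, Invent. Math. 120 (1995).
- [Vä] J. Väisälä, *Gromov hyperbolic spaces*, Expo. Math. 23 (2005).
- [Wi] D. Wise, *Complete square complexes*, Comment. Math. Helv. 82 (2007).
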